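\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[round]{natbib}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\def\E{\mathbb{E}}
\def\acc{\mathsf{acc}}
\def\rej{\mathsf{rej}}
\def\chk{\mathsf{check}}
\def\fin{\mathrm{fin}}

\title{No finite revelation principle for multi-agent contracting with limited commitment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A principal who cannot commit to how she will use a report needs no more messages than there are types, provided she faces a single agent. This bound is known to fail with several agents, and it has been open whether any other bound holds. I show that none does. With two agents, two independent types each, and finitely many actions, every finite mechanism can be nearly worthless while an infinite one is nearly first-best. When finitely many messages suffice, their number has no computable bound, and no algorithm approximates the principal's optimal payoff. With three types per agent, these results hold even if transfers are contractible. What survives is that posterior beliefs can serve as messages and an optimal mechanism exists.
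\end{abstract}

\clearpage
\section{Introduction}

Mechanism design usually lets the principal bind herself to a response before she hears any report. Many principals cannot do this. A regulator revises her targets after seeing firms' cost statements, and a seller decides whether to hold an auction after sounding out bidders. The revelation principle then fails, and even the choice of a message space becomes part of the design problem. For a single agent with finitely many types, \citet{BS01} resolve this difficulty: an optimal contract needs only as many messages as there are types. For several agents, \citet{BS00} and \citet{ER08} show by example that more messages can be needed. Their examples leave open how many. Is there a bound in terms of the numbers of types and actions? Is a finite message space always enough? Can the optimal payoff be computed at all?

This paper answers all three questions in the negative, in the smallest setting with two privately informed agents. Each agent (he) has two equally likely types, types are independent, and the principal (she) has finitely many actions. The main result (Theorem \ref{thm:main}) turns any computer program into such an environment. If the program does not reject its input, the principal can obtain almost her full-information payoff. But in any equilibrium that gives her more than a negligible payoff, the agents must use a separate message for every configuration the program visits. If the program rejects, no such equilibrium exists.

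The argument adapts an idea of \citet{Yan26}, who studies bidders talking to a seller before she chooses an auction. In his model a bidder can fall back on a ``nonactive'' message worth zero. Any other message survives only if it does at least as well against the seller's best response, and that response depends on what the other bidders say. Applying this comparison at the lowest reserve and at the boundary between messages, he shows that monotone communication unravels to two messages.

I use the same comparison to make the message set grow. Suppose an active message exposes its sender to a penalty, and the principal is willing to compensate him only when the other agent sends one particular message. The second message must then be on the equilibrium path. Its sender is exposed in turn, precisely because the first message is on path, so a third is needed. The principal's payoffs determine which message calls for which, and they can be chosen so that the chain carries out a computation.

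This also explains why one agent is special. With one agent, deleting messages and reweighting the rest leaves the payoff from each remaining message unchanged. With two, the frequency of each message enters the other agent's incentive constraints, and he has constraints for every message he uses.

A weaker principle does survive (Proposition \ref{prop:posteriors}). Each agent can be asked to announce the posterior that the principal should hold about him, and an optimal mechanism of this kind exists. Theorem \ref{thm:main} shows that this infinite message space cannot be replaced by a finite one, even approximately.

\subsection{Related Literature}

The closest papers are those on the revelation principle under imperfect commitment, a literature motivated by the ratchet effect \citep{LT88}. The counterexample of \citet{BS00} has two agents, only one of whom is privately informed. \citet{ER08} show that ex-ante transfers restore direct mechanisms in that case, but not when several agents are informed. Both papers compare direct mechanisms with slightly larger ones. To my knowledge, there was previously neither an upper bound on the number of messages with several informed agents nor a finite environment that requires infinitely many.

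A second line of work changes the communication technology. \citet{BS07} and \citet{DS22} let the principal observe a garbling of a single agent's report, and \citet{LY22} use a mediator. Treating posteriors as messages, as I do in section \ref{sec:posteriors}, is familiar from \citet{DS22}, \citet{KG11} and \citet{LR20}. Other papers analyze particular multi-agent problems directly, including the auctions of \citet{Skreta15} and \citet{LMSZ19}. Recent work by \citet{Whitmeyer26} and \citet{Iakovlev26} considers how the treatment of equilibrium multiplicity affects revelation and elicitation. Here the principal always gets her preferred equilibrium.

Besides the unraveling argument, I take from \citet{Yan26} the device, used in his non-monotone examples, of letting indifferent types mix so as to place the principal's posteriors exactly. The computational tools are standard. Two-counter machines and their encoding in one integer are due to \citet{Minsky67}, and verifying a guess on a parallel branch is the idea of alternation \citep{CKS81}. Counter machines have been used to prove undecidability in stochastic games of unbounded length \citep{UW11}. The game here has one round of messages and one decision.

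Section \ref{sec:model} gives the model and an example. Section \ref{sec:main} states and proves the main result, and section \ref{sec:posteriors} gives the positive result. Section \ref{sec:extensions} adds transfers and discusses limitations.

\section{Model}\label{sec:model}

There are a principal and $n\geq2$ agents. Agent $i$ privately observes a type $\theta_i$ in a finite set $\Theta_i$. Types are independent, with full-support priors $\pi_i$. A decision is a pair $(x,a)\in X\times A$, and payoffs are $v(x,a,\theta)$ for the principal and $u_i(x,a,\theta)$ for agent $i$. The principal can commit to $x$ but not to $a$. Each agent has an outside option worth $0$. An environment is \emph{finite} if $X$ and $A$ are finite and all priors and payoffs are rational.

A \emph{mechanism} consists of a standard Borel message space $M_i$ for each agent and a measurable map from message profiles to lotteries over $X$. In the first stage, the agents send messages simultaneously. In the second stage, the principal observes the messages and the realized $x$, updates her beliefs, and chooses $a$. A mechanism is \emph{finite} if every $M_i$ is finite.

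\subsection{Motivating example}\label{sec:example}

Let $n=2$, let nothing be contractible, and let each $\theta_i$ be $-2$ or $1$ with equal probability. Write $y_i$ for the principal's posterior mean of $\theta_i$, and $j$ for the agent other than $i$. The principal decides whether to undertake a project that pays her $\theta_1+\theta_2-\frac32$. She is willing to do so only if $y_1,y_2\geq\frac12$. For each $i$ she also makes four minor yes-or-no decisions. A ``no'' pays her nothing, and a ``yes'' pays her, respectively, a small $\delta>0$ times
\[
\theta_j,\qquad 3\theta_i-\theta_j,\qquad \theta_i-2\theta_j,\qquad 2\theta_j-\theta_i .
\]
The low type of agent $i$ always gets $0$. The high type loses $1$ if the first two answers are yes and gains $8$ if the last two are yes. Given that the principal best responds, he is penalized whenever $0<y_j<3y_i$, is never penalized when $y_i<0$, and can receive the bonus only when $y_j=y_i/2$.

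With finitely many messages, the project is never undertaken. The prior mean is negative, so some on-path message has $y_i<0$, and it secures the high type at least $0$. Call an on-path message of agent $i$ \emph{exposed} if agent $j$ has an on-path message with $0<y_j<3y_i$. Messages that trigger the project are exposed. If exposed messages exist, take one with the lowest posterior mean across both agents, say $y_i$. The high type sends it, so its penalty must be offset by a bonus. Hence agent $j$ has an on-path message with $y_j=y_i/2$. That message is exposed too, since $0<y_i<3y_j$, which contradicts the choice of $y_i$. The principal's payoff is therefore $O(\delta)$.

With infinitely many messages there need not be a lowest one. Let each agent induce the mean $2^{-k}$ with probability $\frac{9}{32}2^{-k}$ for $k=0,1,2,\dots$, and the mean $-2$ with probability $\frac7{16}$. These average to the prior mean $-\frac12$. For $k\geq1$, message $k$ is penalized exactly eight times as often as it is eligible for the bonus, and for $k=0$ four times as often. The principal is indifferent about the bonus whenever it is available. Let her always pay it when $k\geq1$, and pay it half the time when $k=0$. Every message then gives each type $0$, so this is an equilibrium. The project alone earns her $\frac12(\frac9{32})^2$, however small $\delta$ is.

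\subsection{Solution concept}

Let $\sigma_i(\cdot\mid t)$ be the distribution of messages sent by type $t$ of agent $i$, and let $\mu_i=\sum_t\pi_i(t)\sigma_i(\cdot\mid t)$. Message $m_i$ induces the posterior $p_i(m_i)$ given by
\[
p_i(m_i)(t)=\pi_i(t)\,\frac{d\sigma_i(\cdot\mid t)}{d\mu_i}(m_i).
\]
By independence, the posterior after a profile $m$ is the product of the $p_i(m_i)$. Let $w_i(m_i,t)$ be the expected payoff of type $t$ from message $m_i$, and let $U_i(t)=\int w_i(m_i,t)\,\sigma_i(dm_i\mid t)$.

\begin{definition}\label{def:eq}
A mechanism and a strategy profile form an \textnormal{equilibrium} if the following hold.
\begin{enumerate}
\item \textbf{Principal optimality:} With probability one, $a$ maximizes the principal's expected payoff given $x$ and her posterior.
\item \textbf{Agent optimality:} For all $i$ and $t$, $w_i(m_i,t)\leq U_i(t)$ for $\mu_i$-almost every $m_i$.
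\item \textbf{Participation:} $U_i(t)\geq0$ for all $i$ and $t$.
\end{enumerate}
\end{definition}

Every perfect Bayesian equilibrium satisfies the first two conditions, so my upper bounds on payoffs apply under any refinement. In the equilibria constructed for Theorem \ref{thm:main}, every message has positive probability. They are therefore perfect Bayesian and involve no off-path beliefs.

Agent $i$ \emph{uses at least $N$ messages} if no set of fewer than $N$ messages has $\mu_i$-probability one. Let $V$ be the supremum of the principal's payoff over all equilibria, and let $V^{\fin}$ be the supremum over equilibria of finite mechanisms.

\subsection{Two-counter machines}

A \emph{two-counter machine} has two nonnegative integer counters and finitely many states, including a start state $s_0$ and halting states $\acc$ and $\rej$. Each nonhalting state carries one instruction. It either increments a given counter and moves to a given state, or tests whether a given counter is positive, decrements it if so, and moves to one of two given states according to the result. On input $e$ the counters start at $(e,0)$. The machine \emph{accepts} if it reaches $\acc$ and \emph{rejects} if it reaches $\rej$.

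Such machines simulate Turing machines under a computable encoding of inputs \citep[chapter 14]{Minsky67}. In particular, there is a fixed machine $\mathcal U$ for which no decidable set contains all accepted inputs and no rejected input.\footnote{Let $\mathcal U$ run the $k$th program on input $k$, accepting if the output is $0$ and rejecting if it is $1$.}

I encode counters $(k_1,k_2)$ as $z=2^{k_1}3^{k_2}$ and call the pair $(s,z)$ a \emph{configuration}. The run starts at $\omega_0=(s_0,z_0)$, where $z_0=2^e$. The residue $r=z\bmod 6$ determines which counters are positive, so one step takes the form
\[
(s,z)\longmapsto\bigl(s^+(s,r),\ \rho(s,r)\,z\bigr),\qquad \rho(s,r)\in\{\tfrac13,\tfrac12,1,2,3\}.
\]

\section{Equilibrium analysis for two agents}\label{sec:main}

Fix a rational $\epsilon\in(0,\frac12)$. Call a finite environment \emph{binary} if there are two agents, each has two equally likely types $L$ and $H$, $X$ is a singleton, and each agent's payoff depends only on $a$ and his own type.

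\begin{theorem}\label{thm:main}
From any two-counter machine and any input, one can compute a binary environment in which the principal's full-information payoff lies in $[1,1+\epsilon]$ and the following hold.
\begin{enumerate}
\item If the machine does not reject, some equilibrium gives the principal at least $1-\epsilon$. If the machine accepts, the mechanism can be taken to be finite.
\item If an equilibrium gives the principal more than $\epsilon$, then the machine does not reject, and each agent uses at least as many messages as there are distinct configurations in the run.
\end{enumerate}
The number of actions depends only on the machine, not on the input or on $\epsilon$.
\end{theorem}

The intuition extends that of the example, where each message called for one with half its posterior mean. Here posteriors stand for configurations, and each calls for the next. The obstacle is that a binary type makes the posterior a single number, from which finitely many actions cannot read off a residue modulo $6$. However, a message with an interior posterior is sent by both types, so it must satisfy two incentive constraints. The high type's constraint guesses the residue and advances the computation. The low type's constraint starts a second chain of messages that verifies the guess. Most messages in these chains are rare, which is why they cost the principal little.

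\begin{corollary}\label{cor:main}
There is a number $\bar A$ such that the following hold among binary environments with at most $\bar A$ actions and full-information payoff in $[1,1+\epsilon]$.
\begin{enumerate}
\item In some environment, $V\geq1-\epsilon$ and $V^{\fin}\leq\epsilon$.
\item No computable function $N$ of the environment has the following property: whenever a finite mechanism can give the principal at least $1-\epsilon$, one with at most $N$ messages per agent can give her more than $\epsilon$.
\item No algorithm estimates $V$, or $V^{\fin}$, with error always less than $\frac12-\epsilon$.
\end{enumerate}
\end{corollary}

\begin{proof}
For the first claim, use a machine that increments a counter forever. For the others, use $\mathcal U$. A halting run repeats no configuration, so a function $N$ as in the second claim would bound the length of every accepting run. Acceptance would then be decidable, contrary to the choice of $\mathcal U$. Finally, $V$ and $V^{\fin}$ are both at least $1-\epsilon$ on accepted inputs and at most $\epsilon$ on rejected ones. Comparing an estimate with $\frac12$ would separate the two sets.
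\end{proof}

\subsection{Proof}

The proof of Theorem \ref{thm:main} has four steps.
\begin{enumerate}
\item In a suitable class of environments, equilibrium reduces to an inequality between the probability of a penalty and the probability of a bonus.
\item The run of the machine is described by a set of nodes that is closed under two successor relations.
\item With nodes identified with posteriors, every valuable equilibrium contains such a set.
\item Conversely, every such set with integer coordinates supports a valuable equilibrium.
\end{enumerate}

\paragraph{Penalties and bonuses.}
Identify a posterior with the probability of $H$. When discussing agent $i$, write $p$ for the posterior about him and $q$ for the posterior about the other agent $j$. A \emph{test} is a polynomial $g(p,q)=g_0+g_1p+g_2q+g_3pq$ with rational coefficients. A \emph{strict set} is a finite union of \emph{pieces}, each described by a finite list of inequalities $g>0$. A \emph{weak set} is defined in the same way with inequalities $g\geq0$. For $S\subseteq[0,1]^2$, let $S(p)=\{q:(p,q)\in S\}$.

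Fix a strict set $P$, each of whose pieces lists the inequality $p>\frac35$. Fix also weak sets $B_L,B_H$ and a rational $\Lambda>0$. These data define a binary environment. An action is a vector of binary coordinates of three kinds, and the principal's payoff is the sum over the coordinates set to $1$.
\begin{itemize}
\item The \emph{project} pays her $4$ if both types are $H$, and $-12$ otherwise.
\item For each agent $i$, there is one \emph{bit} for each inequality listed in the descriptions of $P$, $B_L$ and $B_H$, with repeated inequalities receiving separate bits. The bit for test $g$ pays her $\delta\, g(\mathbf 1\{\theta_i=H\},\mathbf 1\{\theta_j=H\})$.
\item For each agent $i$ and type $t$, there is a \emph{switch} that pays her nothing.
\end{itemize}
Choose a rational $\delta>0$ so small that the total payoff from bits never exceeds $\epsilon$ in absolute value. Say that a set \emph{fires} for agent $i$ if, for one of its pieces, all of his bits equal $1$. Type $t$ of agent $i$ loses $1$ if $P$ fires for him. He gains $\Lambda$ if $B_t$ fires for him and his switch for $t$ is on.

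The principal's full-information payoff is $1$ from the project plus an amount in $[0,\epsilon]$ from bits. Given posteriors $(p,q)$, the project pays $16pq-12$ in expectation, so she undertakes it only if $p,q\geq\frac34$. Since tests are affine in each argument, a bit pays $\delta g(p,q)$ in expectation. She must set it to $1$ if $g>0$ and to $0$ if $g<0$.

Let $\nu_i$ denote the distribution of the posterior about agent $i$. The first lemma is the comparison with a nonactive message.

\begin{lemma}\label{lem:compare}
In any equilibrium, for almost every message sent by type $t$ of agent $i$, the induced posterior $p$ satisfies
\begin{equation}\label{eq:compare}
\nu_j(P(p))\leq\Lambda\,\nu_j(B_t(p)).
\end{equation}
\end{lemma}

\begin{proof}
By principal optimality, almost surely $P$ fires whenever $(p,q)\in P$, and $B_t$ fires only if $(p,q)\in B_t$. By Fubini's theorem, for $\mu_i$-almost every message,
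\[
w_i(m_i,t)\leq-\nu_j(P(p))+\Lambda\,\nu_j(B_t(p)).
\]
Posteriors average to $\frac12$, so messages with $p\leq\frac12$ have positive probability. After such a message, the bits for $p>\frac35$ equal $0$ and $P$ does not fire. Agent optimality then gives $U_i(t)\geq0$. It also implies that $w_i(m_i,t)=U_i(t)$ for $\sigma_i(\cdot\mid t)$-almost every $m_i$, which yields \eqref{eq:compare}.
\end{proof}

\begin{lemma}\label{lem:construct}
Let $\nu$ be a distribution on countably many points of $[0,1]$ with mean $\frac12$. Suppose $\nu(P(p))\leq\Lambda\nu(B_t(p))$ for every atom $p$ and both types $t$. Then there is an equilibrium whose messages are the atoms of $\nu$ and in which the principal gets at least $4\nu(\{1\})^2$.
\end{lemma}

The principal uses the switches to pay just enough bonus to cancel the penalty, so that every message is worth zero. The details are in Appendix \ref{app:proofs}.

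\paragraph{Nodes.}
A \emph{label} is a state $s$, a pair $(s,r)$ with $s$ nonhalting and $r\in\{0,\dots,5\}$, or the symbol $\chk$. A \emph{node} is a pair $(\ell,z)$ consisting of a label and a real coordinate $z\geq1$. Each node has the successors below, where any entry with coordinate below $1$ is omitted.
\begin{center}
\begin{tabular}{lll}
\toprule
node & $H$-successors & $L$-successor\\
\midrule
$(s,z)$, $s$ nonhalting & $((s,r),z)$ for $r=0,\dots,5$ & itself\\
$((s,r),z)$ & $(s^+(s,r),\rho(s,r)z)$ & $(\chk,z+6-r)$\\
$(\chk,z)$ & $(\chk,z-6)$; itself if $z=6$ & itself\\
$(\acc,z)$ & itself & itself\\
$(\rej,z)$ & none & itself\\
\bottomrule
\end{tabular}
\end{center}
A set of nodes is \emph{closed} if each of its members has both an $H$-successor and an $L$-successor in the set.

\begin{lemma}\label{lem:closed}
If a closed set contains $\omega_0$, then it contains every configuration of the run, and the machine does not reject. Conversely, if the machine does not reject, there is a closed set that contains $\omega_0$ and has only integer coordinates. It can be taken to be finite if the machine accepts.
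\end{lemma}

The reason is that a wrong guess of $r$ starts a chain of $\chk$ nodes that counts down past $6$ and ends at a node without an $H$-successor. The proof is in Appendix \ref{app:proofs}.

\paragraph{Nodes as posteriors.}
Let $K$ be the number of labels and set $\eta=1/(30K)$. Assign to the labels the numbers $c_\ell=\frac35+3\eta k$, for $k=0,\dots,K-1$. The intervals $(c_\ell,c_\ell+2\eta)$ are disjoint and lie in $(\frac35,\frac7{10})$. For $z>\frac12$, identify $(\ell,z)$ with the posterior
\[
c_\ell+\eta/z\ \in\ (c_\ell,c_\ell+2\eta).
\]
The table consists of finitely many \emph{rules}, say $J$. Each rule sends a label $\ell$ to a label $\ell'$ and transforms the coordinate by a map $\varphi(z)=\rho z+b$, with $\frac13\leq\rho\leq3$ and $|b|\leq6$. The loop at $(\chk,6)$ is a rule with $\varphi(z)=z$ that applies only at $z=6$.

Let $P$ consist of the pairs $(p,q)$ that satisfy one of the following:
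\begin{enumerate}
\item[(P1)] $p>\frac7{10}$ and $q>\frac7{10}$;
\item[(P2)] $p=(s_0,z)$ with $|z-z_0|<1$, and $q>\frac7{10}$;
\item[(P3)] $p=(\ell',z')$ and $q=(\ell,z)$, where $|z'-\varphi(z)|<1$ for some rule from $\ell$ to $\ell'$ with map $\varphi$.
\end{enumerate}
In (P3), multiplying by the positive quantity $(p-c_{\ell'})(q-c_\ell)$ turns the two inequalities on $z'-\varphi(z)$ into tests. The same works for (P2). Thus $P$ is a strict set, and $p>\frac35$ can be added to each piece without changing it.

Let $B_t$ consist of the piece $\{p\geq\frac7{10},\ q=\omega_0\}$ and, for each rule in the column of type $t$, the piece
\begin{gather*}
c_\ell\leq p\leq c_\ell+\eta,\qquad c_{\ell'}\leq q\leq c_{\ell'}+\eta,\\
\eta(p-c_\ell)-\rho\eta(q-c_{\ell'})-b(p-c_\ell)(q-c_{\ell'})=0 .
\end{gather*}
For the loop at $(\chk,6)$, add the condition $p=c_{\chk}+\eta/6$. Each equality is a pair of weak inequalities, so $B_t$ is a weak set. If $p=(\ell,z)$ is a node, the displayed equation rules out $q=c_{\ell'}$ and says that $q=(\ell',\varphi(z))$. Hence
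\begin{equation}\label{eq:sections}
B_t(p)=\{\text{$t$-successors of $p$}\}\ \text{ if $p$ is a node},\qquad B_t(p)=\{\omega_0\}\ \text{ if $p>\tfrac7{10}$}.
\end{equation}
Finally, set
\[
\kappa=\frac{\epsilon}{8K},\qquad \Lambda=81\left(600J+\frac{z_0^2}{\kappa}\right).
\]
This completes the environment. It is computable, and the number of bits depends only on the machine. The next lemma is the central step.

\begin{lemma}\label{lem:sound}
If an equilibrium gives the principal more than $\epsilon$, then the machine does not reject, and every configuration of the run is an atom of both $\nu_1$ and $\nu_2$.
\end{lemma}

\begin{proof}
Call a node $\omega$ \emph{exposed for $i$} if $\nu_i(\{\omega\})>0$ and $\nu_j(P(\omega))>0$.

Bits contribute at most $\epsilon$, so the project is undertaken with positive probability. Both $\nu_1$ and $\nu_2$ therefore put positive mass on $[\frac34,1]$. Type $H$ of agent $i$ sends messages with such posteriors with positive probability, and by (P1) the left side of \eqref{eq:compare} is positive for them. By Lemma \ref{lem:compare} and \eqref{eq:sections}, $\nu_j(\{\omega_0\})>0$. By (P2), $\nu_i(P(\omega_0))>0$. Thus $\omega_0$ is exposed for $j$.

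Now let $\omega$ be exposed for $i$, and fix a type $t$. The posterior $\omega$ is interior and has positive probability, so type $t$ induces it with positive probability. Lemma \ref{lem:compare} gives $\nu_j(B_t(\omega))>0$. By \eqref{eq:sections}, $B_t(\omega)$ is the finite set of $t$-successors of $\omega$, so one of them, $\omega'$, is an atom of $\nu_j$. By (P3), $\omega\in P(\omega')$, and therefore
\[
\nu_i(P(\omega'))\geq\nu_i(\{\omega\})>0.
\]
Thus $\omega'$ is exposed for $j$.

The nodes exposed for at least one agent therefore form a closed set containing $\omega_0$. By Lemma \ref{lem:closed}, the machine does not reject and every configuration of the run is exposed for some agent. A configuration is its own unique $L$-successor, so by the previous paragraph it is exposed for the other agent as well.
\end{proof}

Distinct posteriors require distinct messages, so Lemma \ref{lem:sound} proves part 2 of the theorem. Part 1 is the following lemma.

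\begin{lemma}\label{lem:complete}
If the machine does not reject, some equilibrium gives the principal at least $1-\epsilon$. If it accepts, the mechanism can be taken to be finite.
\end{lemma}

The proof, in Appendix \ref{app:proofs}, gives each node $(\ell,z)$ of a closed set the probability $\kappa/z^2$, and otherwise has the agents reveal their types. Successive nodes then have comparable probabilities, so a fixed bonus covers every penalty however long the run is. This completes the proof of Theorem \ref{thm:main}.

\section{Posteriors as messages}\label{sec:posteriors}

Return to a general finite environment with $n$ agents and any finite $X$. Although no finite message space is adequate, there is a canonical infinite one.

\begin{proposition}\label{prop:posteriors}
In every finite environment, the following hold.
\begin{enumerate}
\item Any equilibrium distribution of $(\theta,x,a)$ also arises in an equilibrium with $M_i=\Delta(\Theta_i)$ in which almost every message equals the posterior it induces.
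\item If an equilibrium exists, the value $V$ is attained.
\end{enumerate}
Moreover, there is an algorithm that takes a finite environment and a rational $c$, and halts if and only if $V<c$.
\end{proposition}

Merging messages that induce the same posterior changes neither the principal's best responses nor any agent's average payoff. The conditions that remain are preserved under weak limits, which gives existence.

The last statement shows that Theorem \ref{thm:main} identifies the exact difficulty of the principal's problem. In the theorem's environments, $V<\frac12$ if and only if the machine rejects. Deciding whether $V<c$ is therefore equivalent to the halting problem.

\section{Extensions and robustness}\label{sec:extensions}

\subsection{Contractible transfers}

Nothing is contractible in a binary environment. One might hope that transfers restore a bound, since the principal could then compensate an exposed agent in cash. Suppose $X=\mathbb R^2$, where $x_i$ is a payment from agent $i$ to the principal and enters both parties' payoffs additively. The principal can commit to any message-contingent payments with finite expectation.

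\begin{proposition}\label{prop:transfers}
With contractible transfers, parts 1 and 2 of Theorem \ref{thm:main} hold for environments with two agents, three independent types each, and a finite number of actions that depends only on the machine. Hence so do the three conclusions of Corollary \ref{cor:main}.
\end{proposition}

The added type is indifferent among all actions. He would claim any cash attached to an exposed message, so cash cannot offset the penalty. The low type in section \ref{sec:example} is already of this kind. The second paragraph of the proof of Proposition \ref{prop:transfers} therefore applies there too, and shows that with two types and arbitrary transfers the project still requires infinitely many messages.

\subsection{Discussion}

The results concern one round of messages that the principal observes directly, as in \citet{BS00,BS01}. Suppose instead that a mediator collects the reports and tells her only the contracted decision and a recommended action. Her problem is then a finite linear program \citep{Myerson82}. Direct observation of the reports thus separates a linear program from an undecidable problem.

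The environments are built for the purpose, and they rely on exact incentive constraints and on the principal's indifference. They rule out a general finite revelation principle, but they do not show that infinitely many messages are needed for generic payoffs. I also leave open whether countably many messages always suffice.

\section{Conclusion}

The single-agent bound on messages under limited commitment has no multi-agent counterpart. With two agents and two types each, one agent's incentive to send a message can require the other agent to send a further one, and these requirements can encode any computation. Finite descriptions of optimal communication must therefore come from restrictions on payoffs or strategies, as in \citet{Yan26}, or from a different communication technology.

\appendix
\section{Appendix: Omitted proofs}\label{app:proofs}

\begin{proof}[Proof of Lemma \ref{lem:construct}.]
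Let type $H$ of each agent send the atom $p$ with probability $2p\,\nu(\{p\})$, and let type $L$ send it with probability $2(1-p)\nu(\{p\})$. These are probability distributions because $\nu$ has mean $\frac12$. Message $p$ has probability $\nu(\{p\})$ and induces the posterior $p$.

The principal undertakes the project if and only if $pq>\frac34$. She sets a bit of $P$ to $1$ if and only if its test is positive, and a bit of $B_t$ to $1$ if and only if its test is nonnegative. Then $P$ and $B_t$ fire exactly when $(p,q)$ belongs to them. After message $p$ from agent $i$, she turns on his switch for type $t$ with probability
\[
\frac{\nu(P(p))}{\Lambda\,\nu(B_t(p))}\in[0,1],
\]
independently of the other message. This ratio is taken to be $0$ when its numerator is $0$.

All of these choices are optimal for her. Every type gets exactly $0$ from every message, so agent optimality and participation hold. After every message profile, the bits and the project each give her a nonnegative expected payoff. The project pays $4$ when both messages equal $1$.
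\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:closed}.]
Let $R$ be closed. Suppose $(\chk,z)\in R$ for an integer $z$ that is not a multiple of $6$. Following $H$-successors lowers the coordinate by $6$ at each step until it lies in $\{1,\dots,5\}$. That node has no $H$-successor, a contradiction. So every integer $\chk$ node in $R$ has a coordinate divisible by $6$.

Now let $(s,z)\in R$ be a nonhalting configuration of the run. Then $((s,r),z)\in R$ for some $r$. Its $L$-successor $(\chk,z+6-r)$ is in $R$, so $r=z\bmod6$. Its $H$-successor is then the next configuration of the run, and it also lies in $R$. By induction from $\omega_0$, the set $R$ contains the whole run. A node labeled $\rej$ has no $H$-successor, so the machine does not reject.

For the converse, let $R$ contain, for every configuration $(s,z)$ of the run:
\begin{itemize}
\item the node $(s,z)$;
\item the node $((s,z\bmod6),z)$, if $s$ is nonhalting;
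\item the nodes $(\chk,z')$ for all multiples $z'$ of $6$ with $6\leq z'\leq z+6$.
\end{itemize}
If the machine does not reject, the table shows that $R$ is closed. Its coordinates are integers, and it is finite if the run is finite.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:complete}.]
Take the closed set $R$ from Lemma \ref{lem:closed}, and give each $(\ell,z)\in R$ the mass $\kappa/z^2$. The total is at most $2\kappa K=\epsilon/4$. Viewing nodes as posteriors, put
\[
\nu(\{1\})=\tfrac12-\sum_{\omega\in R}\omega\,\nu(\{\omega\}),\qquad
\nu(\{0\})=\tfrac12-\sum_{\omega\in R}(1-\omega)\,\nu(\{\omega\}).
\]
Then $\nu$ is a probability distribution with mean $\frac12$, and $\frac12-\frac\epsilon4\leq\nu(\{1\})\leq\frac12$.

I check the hypothesis of Lemma \ref{lem:construct} at each atom. At $p=0$, the set $P(p)$ is empty. At $p=1$,
\[
\nu(P(1))=\nu(\{1\})\leq\tfrac12\leq\Lambda\kappa/z_0^2=\Lambda\,\nu(B_t(1)).
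\]

Now let $p=(\ell',z')\in R$. Since $z'$ is an integer, (P2) applies only if $z'=z_0$. It therefore contributes at most $z_0^2/z'^2$ to $\nu(P(p))$. For a given rule, the condition $|z'-\varphi(z)|<1$ in (P3) confines $z$ to an open interval of length $2/\rho\leq6$, which contains at most six integers. Each such $z\geq1$ satisfies $z'<3z+7\leq10z$, so the corresponding node has mass at most $100\kappa/z'^2$. Summing over the rules gives
\[
\nu(P(p))\leq\frac{600J\kappa+z_0^2}{z'^2}.
\]
Because $R$ is closed, $p$ has a $t$-successor in $R$. Its coordinate is at most $3z'+6\leq9z'$, so
\[
\Lambda\,\nu(B_t(p))\geq\frac{\Lambda\kappa}{81z'^2}=\frac{600J\kappa+z_0^2}{z'^2}.
\]
Lemma \ref{lem:construct} now gives an equilibrium worth at least $(1-\epsilon/2)^2\geq1-\epsilon$ to the principal. Its message set is $R\cup\{0,1\}$, which is finite if the machine accepts.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:posteriors}.]
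Given an equilibrium, let $\lambda$ be the distribution of $(p_1,\dots,p_n,x,a)$ on the compact space $\prod_i\Delta(\Theta_i)\times X\times A$. Conditional on the messages, $\theta$ is distributed according to $\prod_ip_i$ and is independent of $(x,a)$. Thus $\lambda$ determines the distribution of $(\theta,x,a)$. Define
\[
\hat u_{i,t}=\sum_{\theta_{-i}}\Bigl(\prod_{j\neq i}p_j(\theta_j)\Bigr)u_i(x,a,t,\theta_{-i}).
\]
Then $w_i(m_i,t)=\E[\hat u_{i,t}\mid m_i]$ almost surely, and
\begin{equation}\label{eq:U}
U_i(t)=\int\frac{p_i(t)}{\pi_i(t)}\,\hat u_{i,t}\,d\lambda .
\end{equation}
Consequently $\lambda$ has the following properties, with $U_i(t)$ defined by \eqref{eq:U}:
\begin{enumerate}
\item[(a)] the $p_i$ are independent and have means $\pi_i$;
\item[(b)] almost surely, $a$ is optimal for the principal given $x$ and $(p_1,\dots,p_n)$;
\item[(c)] for all $i$ and $t$, $U_i(t)\geq0$, and $\int\phi(p_i)\,(U_i(t)-\hat u_{i,t})\,d\lambda\geq0$ for every continuous $\phi$ with values in $[0,1]$.
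\end{enumerate}
The inequalities in (c) extend to measurable $\phi$ with values in $[0,1]$, since a finite signed measure that is nonnegative on nonnegative continuous functions is nonnegative.

Conversely, let $\lambda$ satisfy (a)--(c), and let $\nu_i$ be its marginal on $p_i$. Let type $t$ draw his message from $\frac{p_i(t)}{\pi_i(t)}\nu_i(dp_i)$. After each profile, draw $x$ and then $a$ from their conditional distributions under $\lambda$. By (a), message $p_i$ induces the posterior $p_i$, and the resulting joint distribution is $\lambda$. Property (b) is principal optimality, and (c) gives agent optimality and participation. This proves part 1.

Properties (a)--(c) are preserved under weak convergence. Indeed, limits of product measures are product measures, (b) restricts the support to a closed set, and all integrands are continuous. The feasible set is therefore compact. The principal's payoff is continuous in $\lambda$, which proves part 2.

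For the last statement, call $\lambda$ \emph{$k$-feasible} if:
\begin{itemize}
\item the $p_i$ are independent, and their coordinates are multiples of $1/k$;
\item the conditions on means in (a), optimality in (b), the inequalities in (c), and the requirement that the principal get at least $c$ all hold up to an additive error $C/k$.
\end{itemize}
All the integrands are polynomials in the posteriors. One can therefore compute a rational $C$, independent of $k$, such that rounding each posterior to the grid turns any exact solution worth at least $c$ into a $k$-feasible one. On the grid it suffices to impose (c) for $\phi$ with values in $\{0,1\}$. Thus $k$-feasibility is a finite system of polynomial inequalities, whose solvability is decidable \citep{Tarski51}.

If $V\geq c$, part 2 and rounding show that the system is solvable for every $k$. If it is solvable for every $k$, any weak limit point of solutions satisfies (a)--(c) and is worth at least $c$. The algorithm searches for a $k$ at which the system has no solution.
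\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transfers}.]
Start from the environment of Theorem \ref{thm:main} for $\epsilon/2$, and modify it as follows. Each agent has types $O$, $H$ and $H'$, with probabilities $\frac12,\frac14,\frac14$. The principal's payoffs treat $H$ and $H'$ as the old type $H$, and $O$ as the old type $L$. Let $p$ now be the posterior probability of $\{H,H'\}$. Call a posterior \emph{balanced} if it gives $H$ and $H'$ equal probability. Add to every piece of each bonus set of agent $i$ two bits that pay
\[
\pm\delta\bigl(\mathbf 1\{\theta_j=H\}-\mathbf 1\{\theta_j=H'\}\bigr),
\]
and reduce $\delta$ so that the bits still total at most $\epsilon/2$. A bonus can now be paid to $i$ only if the posterior about $j$ is balanced. Give type $H$ the payoffs of the old type $H$, give $H'$ the payoffs of the old type $L$, and give $O$ zero from every action. Finally, scale the agents' payoffs by a positive constant so that they are at most $\epsilon/4$ in absolute value.

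Consider any equilibrium. Transfers are fixed when the principal acts, so her best responses do not depend on them. Write $w_i(m_i,t)=d_i(m_i,t)-T_i(m_i)$, where $d_i$ is the expected payoff from actions and $T_i$ is the expected payment. By independence, $T_i$ does not depend on $t$. Let $\underline T=-U_i(O)$. Agent optimality for type $O$ gives $T_i\geq\underline T$ almost everywhere, with equality on almost all messages he sends. Messages with $p\leq\frac12$ have positive probability, and their posteriors give type $O$ probability at least $\frac12$. For almost all of them, $T_i=\underline T$ and no penalty is imposed. Hence $U_i(t)\geq-\underline T$ for $t\in\{H,H'\}$. For almost every message sent by such a type,
\[
d_i(m_i,t)=U_i(t)+T_i(m_i)\geq0 .
\]

It follows that \eqref{eq:compare} holds for types $H$ and $H'$, with the bonus sets $B_H$ and $B_L$ respectively, and with only balanced posteriors counted on the right side. By participation, total expected payments are at most $\epsilon/2$. A payoff above $\epsilon$ therefore requires that the project be undertaken with positive probability.

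Now repeat the proof of Lemma \ref{lem:sound}, identifying each node with its balanced posterior. At least one of $H$ and $H'$ sends messages with $p\geq\frac34$ with positive probability. Both face (P1), and both can then earn a bonus only against the balanced posterior $\omega_0$. So $\omega_0$ is exposed. Every exposed node is induced by both $H$ and $H'$, so it has an exposed successor of each kind. The rest of that proof is unchanged, which gives part 2.

For part 1, use zero transfers and the equilibrium of Lemma \ref{lem:complete}. Types $H$ and $H'$ both follow the strategy of the old type $H$, and type $O$ follows that of the old type $L$. Every posterior is then balanced, so the principal is willing to set the added bits to $1$. Every type again gets zero from every message. The proof of Corollary \ref{cor:main} uses only parts 1 and 2, so its conclusions follow.
\end{proof}

\end{document}
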